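\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Unconditional uniqueness for the NLS on tori]{The Full Range of Unconditional Uniqueness for the Nonlinear Schr\"odinger Equation on Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove unconditional uniqueness for the nonlinear Schr\"odinger equation with any odd power on any rectangular torus of dimension $d\ge2$, in the whole range conjectured by Kishimoto, including the endpoints. For the cubic equation the range is $s\ge\max\{d/6,d/2-1\}$. The proof is a continuity argument in the length of frequency-dependent time intervals.

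In two dimensions, solutions of the cubic equation in $L^\infty_tH^s_x\cap L^3_{t,x}$ remain unique for $s\ge2/15$. In three dimensions, uniqueness in this class fails for the focusing cubic equation for every $s<1/2$.
\end{abstract}

\section{Introduction}

We study the \emph{nonlinear Schr\"odinger equation (NLS)}
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=F(u):=\lambda|u|^{2k}u\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $k\ge1$ is an integer and $\lambda\in\mathbb C$. Rough solutions are usually produced by a fixed point argument in a space which encodes space-time integrability, and they are then known to be unique only in that space. Following Kato \cite{Kato}, one calls uniqueness \emph{unconditional} if it holds in all of $C_tH^s_x$. Herr and Sohinger \cite{HS} proved this for the cubic equation on rectangular tori in a subcritical range, and Kishimoto \cite{Kis} conjectured the precise range for all powers. We prove this conjecture and investigate what happens beyond its range.

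\subsection{Setup of the problem and main results}

The spatial domain is a rational or irrational torus
\[
\D=\prod_{j=1}^d\R\big/\tfrac{2\pi}{\theta_j}\Z,\qquad \theta_1,\dots,\theta_d>0,\qquad d\ge2 .
\]
We write
\[
m=2k+1,\qquad s_c=\frac d2-\frac1k,\qquad s_e=\frac d2-\frac dm .
\]
Here $s_c$ is the scaling exponent, and $s_e$ is the least $s$ for which $H^s\subset L^m$, that is, for which $F(u)$ is locally integrable for all $u\in H^s$. We have $s_e>s_c$ if $d=2$ and $s_c\ge s_e$ if $d\ge3$.

\begin{definition}[Mild solution]\label{def:mild}
Let $s\ge0$ and let $J$ be a compact interval. A mild solution in $H^s$ on $J$ is a function $u\in L^\infty(J;H^s)\cap L^m(J\times\D)$ such that, for all $t_0,t\in J$,
\[
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-t')\Delta}F(u(t'))\,dt'\quad\text{in }H^{-d}.
\]
\end{definition}

These are exactly the distributional solutions in this class, after a modification on a null set of times. They are weakly continuous in $H^s$ and strongly continuous in $H^{s'}$ for $s'<s$. The $L^m$ condition is automatic if $s\ge s_e$. For $k=1$ this is the class of \cite{HS}, except that we do not assume conservation of mass. We say that solutions in a class are \emph{unique} if any two of them which agree at one time coincide.

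\begin{theorem}[Unconditional uniqueness]\label{thm:main}
Let $d\ge2$, $k\ge1$ and $s\ge\max\{s_c,s_e\}$. Solutions of \eqref{NLS} are unique in $C(J;H^s(\D))$. If moreover $s>s_c$, they are unique in $L^\infty(J;H^s(\D))$.
\end{theorem}

For the cubic equation the range is
\[
s\ge\tfrac13\ \ (d=2),\qquad s\ge\tfrac12\ \ (d=3),\qquad s\ge\tfrac d2-1\ \ (d\ge4).
\]
The class in Definition \ref{def:mild} still makes sense below these values. There, dimensions two and three behave differently.

\begin{theorem}\label{thm:2d}
Let $d=2$, $k=1$ and $s\ge\frac2{15}$. Then mild solutions in $H^s$ are unique.
\end{theorem}

\begin{theorem}[Sharpness in dimension three]\label{thm:non}
Let $d=3$, $k=1$, $\lambda=-1$ and $0\ne u_0\in C^\infty(\D)$. Suppose that the smooth solution of \eqref{NLS} exists on $J=[-T,T]$. Then \eqref{NLS} has infinitely many mild solutions
\[
u\in\bigcap_{s<1/2}C(J;H^s\cap L^3)
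\]
with $u(0)=u_0$ and $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$ for all $t\in J$.
\end{theorem}

Finally, we determine when continuity in time can be dropped at $s=s_c$.

\begin{theorem}\label{thm:endpoint}
Let $d\ge3$ and $s=s_c$. The following are equivalent.
\begin{itemize}
\item[(a)] Mild solutions in $H^s$ are unique on every compact interval.
\item[(b)] There is no finite-time blow-up with bounded critical norm: every mild solution in $H^s$ on an interval $[t_0,t_1]$ which belongs to $C((t_0,t_1);H^s)$ belongs to $C([t_0,t_1];H^s)$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not claim that $\frac2{15}$ is optimal. Theorem \ref{thm:non} gives non-uniqueness for $s<\frac12$ in every dimension $d\ge3$, by considering functions of three variables. We do not know whether uniqueness fails for $d\ge4$ and $\frac12\le s<s_c$, or for the defocusing equation below $s_c$.
\end{remark}

\subsection{Previously known results}

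For $k=1$, Herr and Sohinger \cite{HS} used the Gross--Pitaevskii hierarchy to obtain uniqueness on rectangular tori for $s>\frac7{12}$ if $d=2$, for $s>\frac45$ if $d=3$, and for $s>s_c$ if $d\ge4$. On rational tori, Kishimoto \cite{Kis} used normal forms to reach $s>\frac25$ and $s>\frac7{10}$ in the first two cases. For $k\ge2$ he obtained the range $s>s_c$, $s\ge s_e$. He conjectured unconditional well-posedness for $s\ge\max\{s_c,s_e\}$, where the missing part is uniqueness, and he raised the question of irrational tori. The case $d=1$ is settled in \cite{GKO,Kis}, so Theorem \ref{thm:main} completes the proof of the conjecture.

At $s=s_c$ and for $\lambda=\pm1$, the cubic and quintic equations with $s_c\ge1$ were treated by Chen and Holmer \cite{CH1,CH2} and by Chen, Shen and Zhang \cite{CSZ}. Luo and Zheng recently settled the cubic equation in $\dot H^{1/2}(\R^3)$ and in $H^{1/2}(\T^3)$ \cite{LZ1,LZ2}. Our argument gives another proof of these periodic results. To our knowledge, Theorem \ref{thm:main} is new in the following cases:
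\begin{itemize}
\item the cubic equation in dimension two, on every torus;
\item the critical exponent for all $k\ge3$, and for non-real $\lambda$;
\item the subcritical range for general $k$ on irrational tori.
\end{itemize}

Chen, Holmer and Shen \cite{CHS} proved uniqueness in $L^\infty_tH^1_x$ for the defocusing energy-critical equation in dimensions three and four, using conservation of energy and the global theory. Theorem \ref{thm:endpoint} extends this mechanism to every critical exponent and every $\lambda$; note that global well-posedness implies (b). Non-uniqueness for the one-dimensional cubic NLS was shown by Christ \cite{Christ} and Peng \cite{Peng}, for solutions whose nonlinearity is defined in a generalized sense. In Theorem \ref{thm:non} the nonlinearity is an integrable function.

We use several ideas from earlier work. Frequency-dependent time intervals appear in \cite{BGT,IKT}, and partitions of time adapted to the forcing term in \cite{Tat}. The spaces $Y^s$ and the proof of Lemma \ref{lem:multi} come from \cite{HTT,KV}. Uniform smallness of the high frequencies is the hypothesis used in \cite{CH1,CH2}. The space $B^{-1}_{\infty,\infty}$, a weighted form of which enters Proposition \ref{prop:3d}, is used on $\R^3$ in \cite{LZ1}. Theorem \ref{thm:non} is proved by an iteration of convex integration type \cite{DS}. Its building blocks are modelled on the singular solutions of $-\Delta V=V^3$ of \cite{Aviles,Pacard}, which also cause non-uniqueness for the heat equation \cite{NS}.

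\subsection{Organization of the paper}

Section \ref{sec:crit} contains a general regularity criterion, which is conditional on the existence of certain exponents. In Section \ref{sec:adm} we verify its hypotheses and prove Theorems \ref{thm:main} and \ref{thm:endpoint}. Theorem \ref{thm:2d}, which contains the case $d=2$, $k=1$ of Theorem \ref{thm:main}, is proved in Section \ref{sec:2d}. Theorem \ref{thm:non} is proved in Section \ref{sec:non}. Appendix \ref{app} contains the proofs of the linear estimates.

\section{A regularity criterion}\label{sec:crit}

Uniqueness is a local question, so in Sections \ref{sec:crit}--\ref{sec:2d} all time intervals are compact and of length at most one. Constants may depend on $\D,k,\lambda$ and on the exponents involved.

\subsection{Function spaces and linear estimates}

The letters $K,L,M,N$ denote dyadic integers $\ge1$. Fix a smooth $\psi:\R\to[0,1]$ which equals one on $[-1,1]$ and is supported in $[-2,2]$. Let $P_{\le N}$ be the Fourier multiplier with symbol $\prod_j\psi(\xi_j/N)$. Set $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. These operators are uniformly bounded on $L^p$, $1\le p\le\infty$. A function \emph{has frequency at most $N$} if its spatial Fourier support lies in $[-N,N]^d$.

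For right-continuous $g:I\to\mathbb C$ let
\[
\|g\|_{V^2(I)}=\sup_I|g|+\sup_{t_0<\dots<t_n}\Big(\sum_j|g(t_j)-g(t_{j-1})|^2\Big)^{1/2}.
\]
For $u$ with right-continuous Fourier coefficients let
\[
\|u\|_{Y^s(I)}^2=\sum_\xi\langle\xi\rangle^{2s}\big\|e^{it|\xi|^2}\widehat u(t,\xi)\big\|_{V^2(I)}^2 .
\]
This norm controls $\sup_I\|u(t)\|_{H^s}$, increases with $I$, and is subadditive over adjacent intervals. If $u\in Y^s(I)$, then $\|P_{>N}u\|_{Y^s(I)}\to0$. In particular, a mild solution in $Y^s(I)$ belongs to $C(I;H^s)$.

We label mixed norms by reciprocal exponents, $\|u\|_{a,b}=\|u\|_{L^{1/a}_tL^{1/b}_x(I\times\D)}$, and put
\[
\sigma(a,b)=\tfrac d2-2a-db,\qquad
\cA=\Big\{(a,b):0<a<\tfrac d{2(d+2)},\ b\ge0,\ \sigma(a,b)>0\Big\}.
\]
Note that $(a,a)\in\cA$ if and only if $0<\sigma(a,a)<\frac d2$. The first part of the next lemma is a form of the Strichartz estimate of \cite{BD,KV}.

\begin{lemma}\label{lem:lin}
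\begin{itemize}
\item[(i)] If $(a,b)\in\cA$ and $u$ has Fourier support in a cube of side $\lesssim N$, then $\|u\|_{a,b}\lesssim N^{\sigma(a,b)}\|u\|_{Y^0(I)}$.
\item[(ii)] If $i\partial_tu+\Delta u=G\in L^1(I;H^{-d})$ in the mild sense and $t_0\in I$, then
\[
\|P_{\le N}u\|_{Y^s(I)}\lesssim\|u(t_0)\|_{H^s}+\sup_z\Big|\int_I\int_\D G\bar z\Big|,
\]
where $z$ has frequency at most $2N$ and $\|z\|_{Y^{-s}(I)}\le1$. In particular, $\|u\|_{Y^s(I)}\lesssim\|u(t_0)\|_{H^s}+\|G\|_{L^1(I;H^s)}$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:kernel}
Let $\cK_N(t)$ be the convolution kernel of $e^{it\Delta}P_{\le N}$.
\begin{itemize}
\item[(i)] If $|t|\le2/N$, then $\|\cK_N(t)\|_{L^\infty}\lesssim N^d\langle N^2t\rangle^{-d/2}$.
\item[(ii)] If $d=2$ and $1/N\le\tau\le1$, then $\int_{-\tau}^\tau\|\cK_N(t)\|_{L^\infty}\,dt\lesssim N\tau(\log2N)^2$.
\end{itemize}
\end{lemma}

\subsection{The local theory}

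For the rest of this section we assume
\begin{equation}\label{s-range}
0<s<\tfrac d2,\qquad s\ge s_c .
\end{equation}
In multilinear integrals, any factor may be replaced by its complex conjugate. The next two lemmas are standard, and we include the short proofs.

\begin{lemma}\label{lem:multi}
If $w_1,\dots,w_m\in L^m(I\times\D)$ and $z$ has bounded frequency, then
\[
\Big|\int_I\int_\D w_1\cdots w_mz\Big|\lesssim\|z\|_{Y^{-s}(I)}\prod_{j=1}^m\|w_j\|_{Y^s(I)} .
\]
\end{lemma}

\begin{proof}
For small $\delta>0$, define $(h,h),(\ell,\ell)\in\cA$ by $\sigma(\ell,\ell)=s+\delta$ and $3\sigma(h,h)=s-(m-2)\delta$. Then
\[
(d+2)\big(3h+(m-2)\ell\big)=(k+1)d-2ks\le d+2,
\]
so that $3h+(m-2)\ell\le1$. Decompose dyadically and put $c_0(L)=L^{-s}\|P_Lz\|_{Y^0}$ and $c_j(L)=L^s\|P_Lw_j\|_{Y^0}$. By symmetry, the frequencies of the $w_j$ may be ordered as $N_1\ge\dots\ge N_m$. The frequency of $z$ then satisfies $N_0\lesssim N_1$.

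Split the Fourier supports of $P_{N_1}w_1$ and $P_{N_0}z$ into cubes of side $N_2$. Each cube interacts with $O(1)$ others. Place these two factors and $P_{N_2}w_2$ in $L^{1/h}_{t,x}$, and the remaining ones in $L^{1/\ell}_{t,x}$. Lemma \ref{lem:lin}(i) and Cauchy--Schwarz over the cubes bound the integral by
\[
C\Big(\frac{N_0}{N_1}\Big)^s\prod_{j=3}^m\Big(\frac{N_j}{N_2}\Big)^\delta\prod_{j=0}^mc_j(N_j).
\]
The sums over $N_4,\dots,N_m$ are geometric, and Schur's test applies to the pairs $(N_0,N_1)$ and $(N_2,N_3)$.
\end{proof}

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(i)] Mild solutions which belong to $Y^s(J)$ are unique.
\item[(ii)] Let $s\ge s_e$, $f_0\in H^s$ and $\eps>0$. There are $\eta,T>0$ such that, whenever $\|f-f_0\|_{H^s}\le\eta$, there is a mild solution $u\in C([-T,T];H^s)$ with $u(0)=f$ and $\sup_t\|u(t)-f_0\|_{H^s}\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
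Let $\mathcal I$ be the Duhamel integral from a point of $I$. Let $u_j=\phi_j+v_j\in L^m(I\times\D)$, $j=1,2$, where $\phi_j$ has frequency at most $2K$, $\|\phi_j\|_{Y^s}\le E$ and $\|v_j\|_{Y^s}\le\eta\le1\le E$. The difference $F(u_1)-F(u_2)$ is a sum of products of $u_1-u_2$ with $m-1$ factors $\phi_j$ or $v_j$. We use Lemma \ref{lem:multi} for the products containing some $v_j$, and the $L^1_tH^s_x$ norm for the others. By Lemma \ref{lem:lin}(ii),
\begin{equation}\label{contr}
\|\mathcal I(F(u_1)-F(u_2))\|_{Y^s(I)}\le\big(C\eta E^{m-2}+C_{K,E}|I|\big)\|u_1-u_2\|_{Y^s(I)} .
\end{equation}
For (i), take $\phi_j=P_{\le K}u_j$ with $K$ large, and apply \eqref{contr} on successive short intervals.

For (ii), take $\eta$ small, choose $K$ with $\|P_{>K}f_0\|_{H^s}\le\eta$, and let $\phi=e^{it\Delta}P_{\le K}f_0$. For small $T$, \eqref{contr} and $\|\mathcal IF(\phi)\|_{Y^s}\le C_{K,E}T$ show that the Duhamel map is a contraction on the ball of radius $C\eta$ about $\phi$ in $Y^s\cap C_tH^s_x$.
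\end{proof}

\subsection{Frequency-dependent time intervals}

\begin{definition}\label{def:adm}
Let $s$ satisfy \eqref{s-range} and let $\beta>0$. Put
\[
\cH=\{(a,b)\in\cA:\sigma(a,b)+\beta a<s\},\qquad \cL=\{(a,b)\in\cA:\sigma(a,b)>s\}.
\]
The pair $(s,\beta)$ is admissible if
\begin{equation}\label{adm}
(1,1)\in\cA+m\cH\qquad\text{and}\qquad(1,1)\in\cA+2\cH+(m-2)\cL .
\end{equation}
\end{definition}

The three sets are convex. Hence \eqref{adm} implies that $(1,1)\in\cA+n\cH+(m-n)\cL$ for all $2\le n\le m$.

\begin{proposition}\label{prop:crit}
Let $(s,\beta)$ be admissible and $E\ge1$. There is $\eta=\eta(E)>0$ with the following property. If $u$ is a mild solution on $J$ such that
\begin{equation}\label{tail}
\sup_J\|u(t)\|_{H^s}\le E,\qquad\sup_J\|P_{>K}u(t)\|_{H^s}\le\eta\quad\text{for some }K,
\end{equation}
and $F(u)\in L^1(J;H^{s-\beta})$, then $u\in Y^s(J)$.
\end{proposition}

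We measure subintervals $I\subset J$ by
\[
\omega(I)=\int_I\big(1+\|F(u(t))\|_{H^{s-\beta}}\big)\,dt,
\]
and for $\varrho>0$ we define
\[
[w]_\varrho=\sup_N\ \sup_{\omega(I)\le\varrho N^{-\beta}}\|P_{\le N}w\|_{Y^s(I)} .
\]
Every interval can be cut into any number of pieces of equal $\omega$-measure. Therefore
\begin{equation}\label{double}
[w]_{2\varrho}\le2[w]_\varrho,\qquad [w]_\varrho\le\|w\|_{Y^s(J)}=\lim_{\varrho'\to\infty}[w]_{\varrho'} .
\end{equation}
The key point is that the following estimate is uniform in $\varrho$.

\begin{lemma}\label{lem:key}
Let $(s,\beta)$ be admissible and $w_1,\dots,w_m\in L^m(J\times\D)$. If $\omega(I)\le\varrho N^{-\beta}$ and $z$ has frequency at most $2N$, then
\[
\Big|\int_I\int_\D w_1\cdots w_mz\Big|\lesssim\|z\|_{Y^{-s}(I)}\prod_{j=1}^m[w_j]_\varrho,
\]
with a constant independent of $\varrho$, $N$, $I$ and $\omega$.
\end{lemma}

\begin{proof}
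Split each $w_j$ as $P_{\le N}w_j+P_{>N}w_j$, and consider a term with $n$ factors of the second kind.

\medskip
\textbf{Case 1:} $n\le1$. Only frequencies at most $2mN$ contribute, so we may apply $P_{\le CN}$ to each factor, where $C\ge2m$ is a fixed dyadic number. Cutting $I$ into $O(1)$ pieces gives $\|P_{\le CN}w_j\|_{Y^s(I)}\lesssim[w_j]_\varrho$. Now use Lemma \ref{lem:multi}.

\medskip
\textbf{Case 2:} $n\ge2$. Choose $p_0\in\cA$, $p_1\in\cH$ and $p_2\in\cL$ with $p_0+np_1+(m-n)p_2=(1,1)$, and write $p_1=(a,b)$. For $M>N$, cut $I$ into $O((M/N)^\beta)$ intervals of $\omega$-measure at most $\varrho(2M)^{-\beta}$. On each of them, the $Y^0$ norm of $P_Mw=P_MP_{\le2M}w$ is $\lesssim M^{-s}[w]_\varrho$. By Lemma \ref{lem:lin}(i) and the definition of $\cH$,
\[
\|P_{>N}w\|_{p_1}\lesssim\sum_{M>N}\Big(\frac MN\Big)^{\beta a}M^{\sigma(p_1)-s}[w]_\varrho\lesssim N^{\sigma(p_1)-s}[w]_\varrho .
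\]
By the definition of $\cL$,
\[
\|P_{\le N}w\|_{p_2}\lesssim\sum_{L\le2N}L^{\sigma(p_2)-s}[w]_\varrho\lesssim N^{\sigma(p_2)-s}[w]_\varrho .
\]
Finally, $\|z\|_{p_0}\lesssim N^{\sigma(p_0)+s}\|z\|_{Y^{-s}(I)}$. We conclude by H\"older's inequality, since the exponents of $N$ add up to
\[
(m+1)\tfrac d2-(d+2)-(m-1)s=2k(s_c-s)\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
By subadditivity, we may assume that $\omega(J)$ is small in terms of $K,E,\eta$. Write $u=\phi+v$ with $\phi=P_{\le K}u$. Lemma \ref{lem:lin}(ii) gives $\|\phi\|_{Y^s(J)}\lesssim E+K^\beta\omega(J)\lesssim E$. The same lemma gives
\begin{equation}\label{start}
[v]_\varrho\le C_0(\eta+\varrho),
\end{equation}
because $|\int_I\int F(u)\bar z|\lesssim N^\beta\omega(I)\|z\|_{Y^{-s}(I)}$ when $z$ has frequency at most $2N$.

Now expand $F(\phi+v)$. The terms with at most one factor $v$ have $L^1(J;H^s)$ norm at most $C_{K,E}|J|$, which we may assume to be at most $\eta$. To the other terms we apply Lemma \ref{lem:key}, with $P_{>K}z$ as test function. After increasing $C_0$, Lemma \ref{lem:lin}(ii) yields
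\begin{equation}\label{boot}
[v]_\varrho\le2C_0\eta+C_0[v]_\varrho^2\big(E+[v]_\varrho\big)^{m-2}\qquad\text{for all }\varrho>0,
\end{equation}
where $C_0$ is independent of $E,K,\eta,\varrho$.

Suppose that $[v]_\varrho\le3C_0\eta$. Then $[v]_{2\varrho}\le6C_0\eta$ by \eqref{double}. If $\eta$ is small in terms of $E$, \eqref{boot} improves this to $[v]_{2\varrho}\le3C_0\eta$. By \eqref{start}, we can begin this induction at $\varrho=\eta$. Letting $\varrho\to\infty$ gives $\|v\|_{Y^s(J)}\le3C_0\eta$.
\end{proof}

\section{Admissibility and the proofs of Theorems \ref{thm:main} and \ref{thm:endpoint}}\label{sec:adm}

\begin{proposition}\label{prop:adm}
The pair $(s,\beta)$ is admissible in each of the following cases:
\begin{itemize}
\item[(I)] $d>2+\frac1k$, $s=s_c$ and $\beta=2$;
\item[(II)] $d=3$, $k=1$, $s=\frac12$ and $0<\beta<2$;
\item[(III)] $d=2$, $k\ge2$, $0<\beta<2$ and $s\le s_e$ is sufficiently close to $s_e$.
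\end{itemize}
\end{proposition}

In case (II), Sobolev embedding alone does not give $F(u)\in L^1_tH^{s-\beta}_x$ for any $\beta<2$. The next result supplies the missing gain.

\begin{proposition}\label{prop:3d}
Let $d=3$, $k=1$, $s=\frac12$ and $E\ge1$. If $u$ is a mild solution satisfying \eqref{tail} with $\eta$ small in terms of $E$, then $F(u)\in L^1(J;H^{1/2-\beta})$ for all $\beta>\frac{15}8$.
\end{proposition}

We first deduce the theorems from these propositions.

\begin{corollary}\label{cor}
Let $d\ge3$, $s=s_c$ and $E\ge1$. There is $\eta_*(E)>0$ such that every mild solution satisfying \eqref{tail} with $\eta=\eta_*(E)$ belongs to $Y^s(J)$.
\end{corollary}

\begin{proof}
For $d=3$ and $k=1$, combine Propositions \ref{prop:crit}, \ref{prop:adm} and \ref{prop:3d}. Otherwise $d>2+\frac1k$. Recall the multiplication law $H^{s_1}\cdot H^{s_2}\subset H^{s_1+s_2-d/2}$, valid for $s_1,s_2<\frac d2$ with $s_1+s_2>0$. It shows inductively that a product of $j\le m$ functions in $H^{s_c}$ lies in $H^{d/2-j/k}$, since $d-j/k>0$. Thus $F(u)\in L^\infty(J;H^{s_c-2})$, and Proposition \ref{prop:crit} applies with case (I).
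\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local}(i), it suffices to show that all the solutions in question lie in one space $Y^{s'}(J)$ with $s'$ as in \eqref{s-range}. Note that every $u\in C(J;H^{s'})$ satisfies \eqref{tail} in $H^{s'}$ for each $\eta>0$, since $u(J)$ is compact.

If $d\ge3$, then $u\in C(J;H^{s_c})$ and Corollary \ref{cor} applies. If $d=2$ and $k\ge2$, fix $\beta\in(1+s_e,2)$ and then $s'<s_e$ as in (III). We have $u\in C(J;H^{s'})$ and $F(u)\in L^\infty(J;L^1)\subset L^1(J;H^{s'-\beta})$, so Proposition \ref{prop:crit} applies. The case $d=2$, $k=1$ is contained in Theorem \ref{thm:2d}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endpoint}]
If (a) holds, Lemma \ref{lem:local}(ii) shows that every mild solution is continuous in $H^s$, which gives (b).

Assume (b), and let $u$ be a mild solution on $J$, bounded in $H^s$ by $E\ge1$. By Theorem \ref{thm:main}, it suffices to prove that $u$ is continuous. Let $\Sigma$ be the compact set of times which have no neighbourhood in $J$ on which $u$ is continuous, and suppose that $\Sigma\ne\emptyset$. The map $u|_\Sigma:\Sigma\to H^s$ is the pointwise limit of the continuous maps $P_{\le N}u$. By Baire's theorem it is continuous at some $t_0\in\Sigma$.

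Apply Lemma \ref{lem:local}(ii) with $f_0=u(t_0)$ and $\eps=\eta_*(E)/2$, obtaining $\eta\le\eps$ and $T$. Choose $0<r\le T$ such that $\|u(t)-f_0\|_{H^s}\le\eta$ for all $t\in\Sigma$ with $|t-t_0|\le r$. If $t\in J\setminus\Sigma$ and $|t-t_0|\le r$, let $t_1$ be the point of $\Sigma$ between $t_0$ and $t$ which is closest to $t$. By (b), $u$ is continuous on the closed interval between $t_1$ and $t$. By Theorem \ref{thm:main}, it agrees there with the solution of Lemma \ref{lem:local}(ii) issuing from $u(t_1)$ at time $t_1$.

Hence $\|u(t)-f_0\|_{H^s}\le\eps$ for all $t\in J$ with $|t-t_0|\le r$. So \eqref{tail} holds near $t_0$ with $\eta_*(E)$ and a large $K$. By Corollary \ref{cor}, $u$ is continuous near $t_0$, a contradiction.
\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:adm}]
In (III), membership of fixed points in $\cH$ and $\cL$ is an open condition on $s$, so we may take $s=s_e$. A point $(a,b)\in\cA$ then lies in $\cH$ if $b>\frac1{kd}$ in case (I), and if $b\ge\frac1m$ in cases (II) and (III).

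\medskip
\textbf{Case (II).} Here $\cA$ is given by $0<a<\frac3{10}$, $b\ge0$, $2a+3b<\frac32$, and $\cL$ by the further condition $2a+3b<1$. We have
\[
(1,1)=(\tfrac7{25},0)+3(\tfrac6{25},\tfrac13)=(\tfrac{13}{50},\tfrac29)+2(\tfrac6{25},\tfrac13)+(\tfrac{13}{50},\tfrac19).
\]

\medskip
\textbf{Cases (I) and (III).} Put $e=\frac1{m+1}$. In case (I) we have $kd\ge m+1$, so $e\ge\frac1{kd}$ and $(e,e)$ is an interior point of $\cA$. The first relation in \eqref{adm} follows from $(1,1)=(e,e-m\delta)+m(e,e+\delta)$ with small $\delta>0$. In case (III) we use $(1,1)=(e,0)+m(e,\frac1m)$, noting that $e<\frac14$ and $e+\frac1m<\frac12$.

For the second relation, let $\ell$ be slightly smaller than $\ell_0=(\frac d2-s)/(d+2)$, so that $(\ell,\ell)\in\cL$. Put $h=\frac13(1-(m-2)\ell)$. It suffices to check that $(h,h)\in\cH$. As $\ell\to\ell_0$, $h$ tends to
\[
h_0=\frac{kd+1}{3k(d+2)}\ \text{ in case (I)},\qquad h_0=\frac{m+2}{6m}\ \text{ in case (III)}.
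\]
In case (I), $h_0<\frac d{2(d+2)}$ because $kd>2$. Also $h_0>\frac1{kd}$, because $d(kd+1)>3(d+2)$ for $d\ge4$ and for $d=3$, $k\ge2$. In case (III), $\frac1m<h_0<\frac14$ because $m>4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:3d}]
Fix $N_*\ge1$, let $w_M=\min\{M,N_*\}^{1/8}$, and define
\[
\nu(t)=\sup_Mw_MM^{-1}\|P_Mu(t)\|_{L^\infty},
\]
extended by zero outside $J$. By Bernstein's inequality, $\nu\lesssim N_*^{1/8}E$. We shall bound $\|\nu\|_{L^4}$ independently of $N_*$.

Let $c_L(t)=L^{1/2}\|P_Lu(t)\|_{L^2}$. In $P_MF(u)$, only triples of frequencies $N_1\ge N_2\ge N_3$ with $N_1\ge M/12$ contribute. For these, $w_M\lesssim(N_1/N_3)^{1/8}w_{N_3}$. Place the factors in $L^2$, $L^2$, $L^\infty$ and sum over $N_3$. By Schur's test,
\begin{align*}
w_M\|P_MF(u)\|_{L^1}&\lesssim\nu\sum_{N_1,N_2,N_3}\Big(\frac{N_1}{N_3}\Big)^{1/8}\frac{N_3}{(N_1N_2)^{1/2}}c_{N_1}c_{N_2}\\
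&\lesssim\nu\sum_{N_1,N_2}\Big(\frac{N_2}{N_1}\Big)^{3/8}c_{N_1}c_{N_2}\lesssim\nu E\Big(\sum_{N_1\ge M/12}c_{N_1}^2\Big)^{1/2}.
\end{align*}
Consequently, at each time,
\begin{equation}\label{Fnu}
w_M\|P_MF(u)\|_{L^1}\lesssim
\begin{cases}E^2\nu&\text{for all }M,\\ E\eta\,\nu&\text{for }M\ge64K.\end{cases}
\end{equation}

Cut $J$ into at most $M$ intervals $[t_j,t_{j+1}]$ of length at most $1/M$. On each of them put $g_M(t)=M^{-1}\|e^{i(t-t_j)\Delta}P_Mu(t_j)\|_{L^\infty}$. Lemma \ref{lem:lin}(i) with $(a,b)=(\frac14,0)$ bounds the $L^4$ norm of $g_M$ on each interval by $CM^{-1/2}E$. Hence $\|g_M\|_{L^4(J)}\lesssim M^{-1/4}E$. Duhamel's formula from $t_j$ and Lemma \ref{lem:kernel}(i) give
\[
M^{-1}\|P_Mu(t)\|_{L^\infty}\le g_M(t)+C\int_JM^2\langle M^2(t-t')\rangle^{-3/2}\|P_MF(u(t'))\|_{L^1}\,dt'.
\]
This convolution is dominated by the Hardy--Littlewood maximal operator $\mathcal M$, uniformly in $M$. Using \eqref{Fnu} for $M\ge64K$ and Bernstein's inequality for $M<64K$, we obtain on $J$
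\[
\nu\lesssim K^{1/8}E+\sum_MM^{1/8}g_M+E\eta\,\mathcal M\nu .
\]
For small $E\eta$, the maximal theorem lets us absorb the last term in $L^4$. Thus $\|\nu\|_{L^4}\lesssim K^{1/8}E$.

Now let $N_*\to\infty$. By monotone convergence and \eqref{Fnu}, $\|P_MF(u)\|_{L^4_tL^1_x}\lesssim_{K,E}M^{-1/8}$. Bernstein's inequality gives $\|P_MF(u)\|_{L^4_tH^{1/2-\beta}_x}\lesssim_{K,E}M^{15/8-\beta}$, which is summable.
\end{proof}

\section{The cubic equation in dimension two: Proof of Theorem \ref{thm:2d}}\label{sec:2d}

Let $d=2$, $k=1$, and let $u$ be a mild solution in $H^{2/15}$ on $J$. In this section constants may depend on $u$, and $A\lessapprox B$ means $A\lesssim_\eps N^\eps B$ for all $\eps>0$. Lemma \ref{lem:lin}, with $a=b$ slightly below $\frac14$, shows that if $w$ has frequency $\lesssim N$ and $i\partial_tw+\Delta w=G$ on $I$, then for $t_0\in I$
\begin{equation}\label{L4}
\|w\|_{Y^0(I)}+\|w\|_{L^4(I\times\D)}\lessapprox\|w(t_0)\|_{L^2}+\|G\|_{L^{4/3}(I\times\D)} .
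\end{equation}

\begin{proposition}\label{prop:2d}
Let $3\le p\le4$ and $\delta=10^{-3}$. If $u\in L^p(J\times\D)$, then $\|P_Nu\|_{L^p(J\times\D)}\lesssim N^{-\delta}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
We have $\|P_Nu\|_{L^\infty}\lesssim N$. So if $u\in L^p$ with $3\le p\le4$, Proposition \ref{prop:2d} gives $\iint|P_Nu|^{p+\delta}\lesssim N^{-2\delta}$, and hence $u\in L^{p+\delta}$. Starting from $p=3$, we reach $u\in L^4$ and $\|P_Nu\|_{L^4}\lesssim N^{-\delta}$ in finitely many steps. For $N\ge16$ we have $P_NF(P_{\le N/16}u)=0$, so
\[
\|P_NF(u)\|_{L^{4/3}}\lesssim\|u\|_{L^4}^2\|P_{>N/16}u\|_{L^4}\lesssim N^{-\delta}.
\]
By \eqref{L4}, $\|P_Nu\|_{Y^0(J)}\lessapprox N^{-\delta}$. Thus $u\in Y^{\delta/2}(J)$, and Lemma \ref{lem:local}(i) applies because $s_c=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:2d}]
Let $\alpha=N^{-2/15}$, so that $\|P_Nu(t)\|_{L^2}\lesssim\alpha$. We estimate the measure of $\Omega_\mu=\{(t,x):|P_Nu|>\mu\}$. Let $\Lambda>0$ and $\tau\in[1/N,1]$ be parameters. Write $F(u)=F_1+F_2$, where $F_1$ is the restriction of $F(u)$ to $\{|u|>\Lambda\}$. Then
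\[
\|F_1\|_{L^1}\lesssim\Lambda^{3-p},\qquad\|F_2\|_{L^{4/3}}^{4/3}\lesssim\Lambda^{4-p}.
\]
Cut $J$ into $O(\tau^{-1}+\alpha^{-4/3}\Lambda^{4-p})$ intervals $I$ such that $|I|\le\tau$ and $\|F_2\|_{L^{4/3}(I\times\D)}\le\alpha$. On each $I$ write $P_Nu=U_1+U_2$, where $U_1$ is the Duhamel integral of $P_NF_1$ from the left endpoint of $I$.

By \eqref{L4}, $\|U_2\|_{L^4(I\times\D)}\lessapprox\alpha$ on each $I$. By Lemma \ref{lem:kernel}(ii) and Young's inequality, $\|U_1\|_{L^1(J;L^\infty)}\lessapprox N\tau\Lambda^{3-p}$. The set of times at which $\|U_1(t)\|_{L^\infty}>\mu/2$ therefore has measure $\lessapprox\mu^{-1}N\tau\Lambda^{3-p}$. Every time slice of $\Omega_\mu$ has measure $\lesssim\alpha^2\mu^{-2}$, and at the remaining times $|U_2|>\mu/2$ on $\Omega_\mu$. Hence
\[
|\Omega_\mu|\lessapprox\mu^{-4}\big(\alpha^4\tau^{-1}+\alpha^{8/3}\Lambda^{4-p}\big)+\mu^{-3}\alpha^2N\tau\Lambda^{3-p}.
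\]

Put $r=p-3\in[0,1]$ and $\gamma=\frac1{225}$. Choose $\Lambda=\alpha^{-2}\mu$ and $\tau=N^{-1-\gamma}\alpha^{-2-2r}\in[1/N,1]$. This gives
\[
\mu^p|\Omega_\mu|\lessapprox N^{1+\gamma}\alpha^{6+2r}\mu^{r-1}+\alpha^{2/3}+N^{-\gamma},
\]
and $\alpha^{2/3}\le N^{-\gamma}$. Define $\mu_0\ge1$ by $\alpha^2\mu_0^{1+r}=N^{-\gamma}$. Since $\frac{1+r^2}{1+r}\ge\frac45$, for $\mu\ge\mu_0$ the first term is at most
\[
N^{1+2\gamma}\alpha^{6+2\frac{1+r^2}{1+r}}\le N^{1+2\gamma}\alpha^{38/5}=N^{2\gamma-1/75}=N^{-\gamma}.
\]
The set $\{|P_Nu|\le\mu_0\}$ contributes $\lesssim\alpha^2\mu_0^{p-2}=N^{-\gamma}$ to $\iint|P_Nu|^p$. There are $O(\log2N)$ dyadic levels between $\mu_0$ and $CN$. We conclude that $\iint|P_Nu|^p\lessapprox N^{-\gamma}$, and $\gamma/4>\delta$.
\end{proof}

\section{Non-uniqueness in dimension three: Proof of Theorem \ref{thm:non}}\label{sec:non}

Let $d=3$ and $J=[-T,T]$, and write $R[u]=i\partial_tu+\Delta u+|u|^2u$.

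\begin{proposition}\label{prop:step}
Let $u\in C^\infty(J\times\D)$ have constant nonzero $L^2_x$ norm, and suppose that $R[u]=0$ for $t\le0$. Let $0\le s<\frac12$ and $\eps>0$. There is $\tilde u\in C^\infty(J\times\D)$ with the same $L^2_x$ norm such that $\tilde u=u$ for $t\le0$ and
\[
\|\tilde u-u\|_{C_tH^s_x}+\|R[\tilde u]\|_{C_tL^1_x}\le\eps,\qquad
\|\tilde u-u\|_{C_tL^3_x}\le\|R[u]\|_{C_tL^1_x}^{1/3}+\eps .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Let $U$ be the smooth solution, and let $\vartheta\in C^\infty(J;\R)$ vanish for $t\le0$. Start from $u^{(0)}=e^{i\vartheta}U$ and apply Proposition \ref{prop:step} repeatedly, with $s_j\uparrow\frac12$ and $\eps_j=8^{-j}\eps$, $j\ge1$. The resulting sequence converges in $C_t(H^s\cap L^3)$ for every $s<\frac12$, and $R[u^{(j)}]\to0$ in $C_tL^1_x$.

We may thus pass to the limit in Duhamel's formula. The limit $u$ is a mild solution with $u(0)=u_0$ and constant mass, and $\|u(T)-e^{i\vartheta(T)}U(T)\|_{L^2}\le\eps$. Since $\vartheta(T)$ and $\eps$ are arbitrary, we obtain infinitely many solutions.
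\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Write $R=R[u]$ and let $n$ be a large integer. Constants may depend on $u$ and $s$ but not on $n$, and all bounds are uniform in $t$. Cut $\D$ into $n^3$ congruent boxes $Q$, each similar to the fundamental domain, and put
\[
b_Q(t)=-\frac1{4\pi}\int_QR(t,x)\,dx,\qquad\text{so that}\qquad|b_Q|+|\partial_tb_Q|\lesssim n^{-3}.
\]
On $Q$, let $r$ be the distance to the centre and $y=\log(c/(nr))$. Here $c>0$ is fixed so that $\{y\ge0\}$ lies in the interior of $Q$. Primes denote derivatives in $y$. For functions of $y$ we have
\begin{equation}\label{EF}
\Delta\big(r^{-1}\Psi\big)=r^{-3}(\Psi''+\Psi'),\qquad dx=4\pi r^3dy .
\end{equation}

\medskip
\textbf{Step 1: The concentrated part.} For $b\in\mathbb C$ with $|b|\le1$ and $y\ge0$, let $\varphi(b,y)=b(1+2|b|^2y)^{-1/2}$. Direct computation gives
\begin{equation}\label{phi}
\varphi'=-|\varphi|^2\varphi,\qquad\int_0^\infty|\varphi|^3dy=|b|,\qquad\int_0^\infty|\varphi''|\,dy=|b|^3 .
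\end{equation}
Moreover $|\varphi|\le\min\{|b|,y^{-1/2}\}$, and $\varphi$ is smooth in $b$ with first derivatives bounded uniformly in $y$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ for $y\le0$ and $\chi=1$ for $y\ge1$. Let $y_*=n^8$ and
\[
\Psi_Q=\chi(y)\chi(y_*-y)\varphi(b_Q(t),y),\qquad V=\sum_Qr^{-1}\Psi_Q,\qquad\zeta_Q=r^{-3}(\chi''+\chi')(y).
\]
These functions are smooth, $\int\zeta_Q=4\pi$, and $|\zeta_Q|\lesssim n^3$. The expression
\[
\Psi_Q''+\Psi_Q'+|\Psi_Q|^2\Psi_Q-b_Q(\chi''+\chi')
\]
is $O(|b_Q|^3)$ on $[0,1]$, equals $\varphi''$ on $[1,y_*-1]$, is $O(y_*^{-1/2})$ on $[y_*-1,y_*]$, and vanishes elsewhere. By \eqref{EF} and \eqref{phi},
\begin{equation}\label{Verr}
\Big\|\Delta V+|V|^2V-\sum_Qb_Q\zeta_Q\Big\|_{L^1}\lesssim n^3\big(n^{-9}+n^{-4}\big)\lesssim n^{-1}
\end{equation}
and
\begin{equation}\label{V3}
\|V\|_{L^3}^3\le4\pi\sum_Q|b_Q|\le\|R\|_{L^1}.
\end{equation}
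On each $Q$ we have $|V|+|\partial_tV|\lesssim n^{-3}r^{-1}$ and $|\nabla V|\lesssim n^{-3}r^{-2}$. Hence $\|V\|_{L^2}+\|\partial_tV\|_{L^2}\lesssim n^{-2}$, and $\|V\|_{W^{1,q}}\lesssim_qn^{-1}$ for $q<\frac32$. Since $W^{1,q}\subset H^s$ for $q$ close to $\frac32$, we get $\|V\|_{H^s}\lesssim n^{-1}$.

\medskip
\textbf{Step 2: The corrector.} The function $S=R+\sum_Qb_Q\zeta_Q$ is smooth, has mean zero on every $Q$, and satisfies $|S|+|\partial_tS|\lesssim1$. Poincar\'e's inequality on the boxes gives $\|S\|_{H^{-1}}+\|\partial_tS\|_{H^{-1}}\lesssim n^{-1}$. Thus $W=-\Delta^{-1}S$ is smooth and satisfies
\[
\|W\|_{H^1}+\|\partial_tW\|_{H^1}\lesssim n^{-1},\qquad\|W\|_{L^\infty}\lesssim\|S\|_{L^2}\lesssim1 .
\]
Let $v=u+W+V$. Since $R+\Delta W=-\sum_Qb_Q\zeta_Q$, we have
\[
R[v]=\Big(\Delta V+|V|^2V-\sum_Qb_Q\zeta_Q\Big)+i\partial_t(W+V)+\big(|v|^2v-|u|^2u-|V|^2V\big).
\]
The last bracket is $O(|W|+|V|+|V|^2)$ pointwise. With \eqref{Verr}, this gives $\|R[v]\|_{L^1}\lesssim n^{-1}$.

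\medskip
\textbf{Step 3: The mass.} Let $\kappa(t)=\|u(t)\|_{L^2}/\|v(t)\|_{L^2}$ and $\tilde u=\kappa v$. As $W+V$ is $O(n^{-1})$ in $C^1_tL^2_x$, we have $|\kappa-1|+|\partial_t\kappa|\lesssim n^{-1}$. Since $v$ is bounded in $L^3$,
\[
R[\tilde u]=\kappa R[v]+i(\partial_t\kappa)v+(\kappa^3-\kappa)|v|^2v=O(n^{-1})\quad\text{in }L^1 .
\]
Likewise, $\tilde u-u=V+O(n^{-1})$ in $H^s\cap L^3$. For $t\le0$ we have $V=W=0$ and $\kappa=1$. The claim follows from \eqref{V3} and the $H^s$ bound on $V$ once $n$ is large.
\end{proof}

\appendix
\section{Proofs of the linear estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
(i) By \cite[Theorem 1.1]{KV}, which builds on \cite{BD}, on every rectangular torus
\[
\|e^{it\Delta}P_{\le N}f\|_{L^p([0,1]\times\D)}\lesssim N^{\frac d2-\frac{d+2}p}\|f\|_{L^2},\qquad p>\tfrac{2(d+2)}d .
\]
By Galilean invariance the same bound holds for $f$ with Fourier support in any cube of side $\lesssim N$. For $p>2$ one has $Y^0\subset V^2_\Delta L^2\subset U^p_\Delta L^2$, and $L^p$ estimates for free solutions extend to $U^p_\Delta L^2$; see \cite[Section 2]{HTT}. This proves the case $a=b$.

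For $b<a$ use Bernstein's inequality. For $b>a$, put $\theta=1-2(b-a)\in(0,1)$ and write $(a,b)=(1-\theta)(0,\frac12)+\theta(\frac a\theta,\frac a\theta)$. Then $\theta\sigma(\frac a\theta,\frac a\theta)=\sigma(a,b)>0$, so $(\frac a\theta,\frac a\theta)\in\cA$. Now interpolate with $L^\infty_tL^2_x$.

(ii) For each $\xi\in[-2N,2N]^d$ in the dual lattice, choose a finite increasing sequence $(t_j^\xi)$ in $I$. Let $\delta_j^\xi$ be the increment of $e^{it|\xi|^2}\widehat u(t,\xi)$ over $[t_{j-1}^\xi,t_j^\xi]$, and let $D^2=\sum_{\xi,j}\langle\xi\rangle^{2s}|\delta_j^\xi|^2$. Define $z$ by $e^{it|\xi|^2}\widehat z(t,\xi)=\langle\xi\rangle^{2s}\delta_j^\xi$ on $[t_{j-1}^\xi,t_j^\xi)$, and by zero elsewhere. Then $\|z\|_{Y^{-s}}\lesssim D$, and the equation gives $|\iint G\bar z|\sim D^2$. Taking the supremum over the sequences proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
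Up to a constant, $\cK_N$ is the product of the sums
\[
S_j=\sum_{n\in\Z}\psi(\theta_jn/N)e^{i\theta_jnx_j-i\theta_j^2n^2t}.
\]
Clearly $|S_j|\lesssim N$. Van der Corput's second derivative test and summation by parts give $|S_j|\lesssim N|t|^{1/2}+|t|^{-1/2}$. For $|t|\le2/N$ this is $\lesssim|t|^{-1/2}$, which proves (i).

For (ii), Weyl differencing and summation by parts give, uniformly in $x_j$,
\[
|S_j|^2\lesssim\sum_{|h|\lesssim N}\min\big\{N,\operatorname{dist}(\theta_j^2ht/\pi,\Z)^{-1}\big\}.
\]
The integral of a summand over $|t|\le\tau$ is $O(N\tau)$ if $h=0$, and $O((\tau+|h|^{-1})\log2N)$ otherwise. Sum over $h$, and use $N\tau\ge1$ and $|\cK_N|\lesssim|S_1|^2+|S_2|^2$.
\end{proof}

\end{document}
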